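\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\F}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\e}{\mathfrak e}
\newcommand{\pa}{\partial}
\newcommand{\tp}{\widetilde\partial}
\newcommand{\tn}{\widetilde\nabla}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
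\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Gravity water waves up to the vorticity time scale]{Three-dimensional gravity water waves with vorticity: existence up to the vorticity time scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that small, smooth solutions of the three-dimensional free boundary Euler equations with gravity, in infinite depth, exist for a time at least $c/\|\omega_0\|_{H^3}$, where $\omega_0$ is the initial vorticity and $c$ is an absolute constant. The data need not be localized, and no condition is imposed on the vorticity at the free boundary. For vorticity of size $\ve_1$, the best previous bound was $\ve_1^{-1+\delta}$, for localized data with vorticity vanishing on the boundary. Using the recently announced blowup for the Euler equations in $\R^3$, we also show that no a priori bound can hold on a longer time scale.
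\end{abstract}

\maketitle

\section{Introduction}

Consider an ideal fluid of infinite depth which fills the region $\D_t=\{(x,y)\in\R^2\times\R: y<h(t,x)\}$. With gravity normalized to one, its velocity $v$ and pressure $p$ solve
\begin{equation}\label{euler}
(\pa_t+v\cdot\nabla)v=-\nabla p-e_3,\qquad \div v=0\qquad\text{in }\D_t.
\end{equation}
The surface is carried by the flow and there is no surface tension:
\begin{equation}\label{bc}
\pa_th+v^1\pa_1h+v^2\pa_2h=v^3,\qquad p=0\qquad\text{on }\pa\D_t .
\end{equation}
We study solutions of finite energy, with $\nabla(p+y)\in L^2$, whose initial data $(v_0,h_0)$ are small. The Taylor sign condition then holds automatically and the problem is locally well-posed; see \cite{CL,Lin,CS,ZZ,SZ,WZZZ} for the local theory in various geometries.

When the vorticity $\omega=\curl v$ vanishes, small solutions disperse. Wu \cite{Wu} and Germain--Masmoudi--Shatah \cite{GMS} proved global existence for localized data. Zheng \cite{Zheng} obtained almost global existence without localization, and global existence with a weight $|x|^\alpha$, for any $\alpha>0$. Very recently Ifrim--Pineau--Tataru \cite{IPT} proved global existence with no localization at all, and at low regularity.

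The vorticity does not disperse. It satisfies $(\pa_t+v\cdot\nabla)\omega=\omega\cdot\nabla v$, so if it is initially of size $\ve_1$, the natural time scale is $1/\ve_1$, however small $\ve_1$ is compared with the size $\ve_0$ of the waves. Ionescu--Lie \cite{IL} reached this time scale for the Euler--Maxwell system, where the irrotational part decays at an integrable rate. For \eqref{euler}--\eqref{bc} the question was raised by Ginsberg \cite{G}. For localized data whose vorticity vanishes on the boundary he obtained the lifespan $\min(\ve_1^{-1/3},\ve_0^{-M})$, with $M$ large if the data are very smooth. Ginsberg--Pusateri \cite{GP} improved this to $\ve_1^{-1+\delta}$ for each $\delta>0$ and $\ve_0\le\ve_0(\delta)$, again for localized data with $\omega_0|_{\pa\D_0}=0$.

Our main theorem removes the loss $\delta$, the localization and the boundary condition.

\begin{theorem}\label{main}
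There are constants $\ve_*,c,C>0$ with the following property. If $\div v_0=0$ and
\[
\|v_0\|_{H^{201}(\D_0)}+\|h_0\|_{H^{201}(\R^2)}\le\ve_*,
\]
then \eqref{euler}--\eqref{bc} has a unique solution with this regularity for
\begin{equation}\label{lifespan}
0\le t\le \frac{c}{\|\omega_0\|_{H^3(\D_0)}}
\end{equation}
(for all $t\ge0$ if $\omega_0=0$). On this interval
\[
\|v(t)\|_{H^{101}(\D_t)}+\|h(t)\|_{H^{101}(\R^2)}\le C,\qquad \|\omega(t)\|_{H^3(\D_t)}\le C\|\omega_0\|_{H^3(\D_0)}.
\]
\end{theorem}

It is a consequence of the following more precise statement.

\begin{theorem}\label{main2}
Let $N=101$. There are $\ve_*,C>0$ such that if $\ve_0\le\ve_*$, $0<\ve_1\le\ve_0^3$, $\div v_0=0$ and
\begin{equation}\label{data}
\|v_0\|_{H^N(\D_0)}+\|h_0\|_{H^N(\R^2)}\le\ve_0,\qquad \|\omega_0\|_{H^3(\D_0)}+\|\omega_0\|_{H^{N-1}(\D_0)}^2\le\ve_1,
\end{equation}
then the solution exists for $0\le t\le\ve_0^3/\ve_1$. At each such time it satisfies the two bounds \eqref{data} with $C\ve_0$ and $C\ve_1$ on the right.
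\end{theorem}

The time scale in these estimates cannot be improved. To show this we use the following result, announced in \cite{OAI} and presented as Theorem 1 of \cite{ZhengE}:
\begin{quote}
(E) There is a divergence-free $\bar v_0\in C_c^\infty(\R^3)$ whose smooth Euler solution $\bar v$ in $\R^3$ has a finite lifespan $T_*$, with $\limsup_{t\uparrow T_*}\|\nabla\bar v(t)\|_{L^\infty}=\infty$.
\end{quote}

\begin{prop}\label{sharp}
Assume \textup{(E)}. There is $C_*$ such that for all $\ve_1,L>0$ there are data with $h_0=0$, $v_0\in C_c^\infty(\D_0)$, $\|v_0\|_{H^{201}}\le C_*\ve_1$ and $\|\omega_0\|_{H^3}=\ve_1$, for which no solution on $[0,C_*/\ve_1]$ satisfies $\|\omega(t)\|_{H^3(\D_t)}+\|h(t)\|_{L^\infty}\le L$ throughout.
\end{prop}

Statement (E) is used nowhere else. Proposition \ref{sharp} excludes a priori bounds, but it does not produce a singular solution of the free boundary problem. The case $\omega_0=0$ of Theorem \ref{main} is due to \cite{IPT}; our proof does not rely on that paper. Unlike \cite{GP}, we obtain no pointwise decay rate, and none holds without localization. We have not tried to lower the Sobolev exponents.

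\subsection{Outline of the proof}
The waves are described by a function $u$ which solves $(\pa_t+i\Lambda^{1/2})u=0$ to first order, where $\Lambda=|\nabla_x|$. As in \cite{Zheng}, we combine a normal form \cite{Sh,GMS} with Strichartz estimates. This gives $u\in L^3_tL^6_x$ as long as a high Sobolev norm stays bounded. After a cubic correction in the spirit of \cite{AD,HIT}, the high energy grows at the rate $\|u\|_{W^{k,\infty}}^2+\ve_1$. The first term misses integrability in time by a logarithm, and the same difficulty appears in the vorticity equation.

We therefore keep the amplitude of the waves inside the spatial integrals. We bound all coefficients pointwise by a slowly varying function $\A(t,x)$, so that the error in the energy estimate is $\int\A^2|\nabla^Nu|^2dx$. Controlling this by a bilinear $L^2_{t,x}$ estimate is the strategy of Ifrim--Tataru \cite{IT}, which is carried out for irrotational waves in \cite{IPT} with interaction Morawetz identities. We obtain the bilinear estimate in another way. Waves of frequency $\mu$ travel at speed about $\mu^{-1/2}$, so they are square integrable in time along every slower curve. The value function of the associated optimal control problem is a bounded weight which decreases along all such curves. We insert it into the energy, like Alinhac's ghost weight \cite{Al2}. Both the energy of much shorter waves and the fluid particles move slowly, so the same weights serve for the waves and for the vorticity.

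The energy estimate is carried out in the fluid, with horizontal derivatives and Alinhac's good unknowns \cite{Al1}, as in \cite{MR}. For this reason no boundary condition on $\omega$ is needed. The terms in the vorticity equation which are linear in the waves are removed by a normal form, an idea of Ginsberg--Pusateri \cite{GP}.

\section{Proof of the main theorem}\label{sec:proof}

From now on $N=101$. We take the local theory in the following standard form (see \cite{ZZ,SZ} and \cite[Sections 2 and 5]{G}, and \cite{WZZZ} for finite depth).

\begin{prop}\label{lwp}
There are $\ve_{\rm loc},T_{\rm loc}>0$ such that divergence-free data with $\|v_0\|_{H^N}+\|h_0\|_{H^N}\le\ve_{\rm loc}$ give rise to a unique solution on $[0,T_{\rm loc}]$, uniformly bounded in $H^N\times H^N$. If the data lie in $H^s\times H^s$ for an integer $s>N$, then so does the solution, on the same interval.
\end{prop}

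By approximation of the data, compactness and uniqueness, it suffices to prove Theorem \ref{main2} for solutions in $H^\infty$.

Fix a smooth radial $\chi$, equal to $1$ on $|\xi|\le1$ and supported in $|\xi|\le2$. For $\la\in2^{\mathbb Z}$ let $P_{\le\la}=\chi(D/\la)$, $P_{>\la}=1-P_{\le\la}$ and $P_\la=P_{\le\la}-P_{\le\la/2}$, all acting in $x$. The letters $\mu,\kappa$ denote dyadic numbers $\ge1$. Homogeneous symbols are always smooth away from the origin. Set
\[
u=h+i\Lambda^{-1/2}\pa_th,\qquad \|f\|_{s,p}=\sum_\la\jb\la^s\|P_\la f\|_{L^p},\qquad \sigma(t)=\|u(t)\|_{56,6}.
\]
Our bootstrap assumptions on an interval $[0,T]$ are
\begin{align}
\sup_{[0,T]}\big(\|v\|_{H^N(\D_t)}+\|h\|_{H^N}\big)+\|\sigma\|_{L^3(0,T)}&\le\ve,\label{boot1}\\
\sup_{[0,T]}\big(\|\omega\|_{H^3(\D_t)}+\|\omega\|^2_{H^{N-1}(\D_t)}\big)&\le\delta,\label{boot2}
\end{align}
where
\begin{equation}\label{boot3}
\ve_0\le\ve\ll1,\qquad 0<\delta\le\ve^3,\qquad \delta T\le\ve^3.
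\end{equation}
They are in force through Section \ref{sec:disp}. Implicit constants never depend on $\ve_0,\ve_1,\ve,\delta,T$.

Let $u_1=P_{\le1}u$, $u_\mu=P_\mu u$ for $\mu\ge2$, and $K(x)=\jb x^{-9/4}$. With $B=v^3|_{\pa\D_t}$, define
\begin{gather}
\e(t)=\sigma(t)^3+\delta,\qquad \rho_\mu=\mu^{40}K*|u_\mu|^2,\qquad \A(t,x)^2=\e+\sum_\mu\rho_\mu,\label{Adef}\\
\B(t)^2=\e+\|\A h\|_{H^N}^2+\|\A B\|_{H^{N-1/2}}^2.\label{Bdef}
\end{gather}
Note that $\int_0^T\e\,dt\le2\ve^3$. The next three propositions are proved in Sections \ref{sec:disp}, \ref{sec:enproof} and \ref{sec:vort}.

\begin{prop}\label{dispprop}
We have $\|\sigma\|_{L^3(0,T)}\lesssim\ve_0+\ve^2+\sup_{[0,T]}(\|v\|_{H^N}+\|h\|_{H^N})$. Moreover, for every Lipschitz curve $\gamma$ in $\R^2$ with $|\gamma'|\le\frac18\mu^{-1/2}$,
\begin{equation}\label{curve}
\int_0^T\rho_\mu(t,\gamma(t))\,dt\lesssim\ve^2\mu^{-50}.
\end{equation}
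\end{prop}

\begin{prop}\label{enprop}
We have $\int_0^T\B^2dt\lesssim\ve^3$, and $\|v\|_{H^N}+\|h\|_{H^N}\lesssim\ve_0+\ve^{3/2}$ on $[0,T]$.
\end{prop}

\begin{prop}\label{vortprop}
On $[0,T]$ we have $\|\omega\|_{H^3}\lesssim\|\omega_0\|_{H^3}$ and $\|\omega\|_{H^{N-1}}^2\lesssim\ve_1+\ve^2\delta$.
\end{prop}

\begin{proof}[Proof of Theorems \ref{main2} and \ref{main}]
By these propositions, the left sides of \eqref{boot1} and \eqref{boot2} are at most $C_1(\ve_0+\ve^{3/2})$ and $C_1(\ve_1+\ve^2\delta)$ for some $C_1\ge1$. Take $\ve=4C_1\ve_0$ and $\delta=4C_1\ve_1$. Then \eqref{boot3} holds for $T\le\ve_0^3/\ve_1$, and for small $\ve_*$ both assumptions improve by a factor of two. Theorem \ref{main2} follows by continuity and Proposition \ref{lwp}.

In the setting of Theorem \ref{main}, $\|\omega_0\|_{H^{100}}^2\lesssim\|\omega_0\|_{L^2}\|\omega_0\|_{H^{200}}$. Hence \eqref{data} holds with $\ve_0=\ve_*$ and $\ve_1=C\|\omega_0\|_{H^3}$, or with any $\ve_1>0$ if $\omega_0=0$. If $\ve_1\le\ve_*^3$ we apply Theorem \ref{main2}. Otherwise the interval \eqref{lifespan} lies in $[0,T_{\rm loc}]$ for small $c$, and the bounds follow from Proposition \ref{lwp}. That proposition also propagates the $H^{201}$ regularity.
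\end{proof}

\section{Derivation of the equations in the half-space and on the boundary}\label{sec:eq}

Let $\Omega=\R^2_x\times(-\infty,0)_z$. On $\Omega$, $\nabla$ is the full gradient and $\pa_3=\pa_z$. Put
\[
\cH f=e^{z\Lambda}f,\qquad \cL f=\nabla\Lambda^{-1/2}\cH f,\qquad \eta=\cH h,\qquad J=1+\pa_z\eta,\qquad b=J^{-1}\nabla\eta .
\]
The operator $\cL$ is an isometry from $L^2(\R^2)$ onto the gradients of harmonic functions in $L^2(\Omega)$, and $\cL^*$ maps $H^s(\Omega)$ to $H^s(\R^2)$ for $s\ge0$. We pull back $v$, $\omega$ and $q=p+y$ by the map $y=z+\eta$, keeping their names. Since $\|\nabla\eta\|_{H^{N-1/2}(\Omega)}\lesssim\ve$, the $H^s$ norms on $\D_t$ and $\Omega$ are equivalent for $0\le s\le N$.

The Eulerian derivatives become $\tp_i=\pa_i-J^{-1}(\pa_i\eta)\pa_z$, $i\in\{t,1,2,3\}$, so that $\tn=\nabla-b\,\pa_z$. For a vector field $X$ let
\[
\widehat X=(JX^1,\ JX^2,\ X^3-X^1\pa_1\eta-X^2\pa_2\eta).
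\]
Then $\div\widehat X=J\,\tn\cdot X$ and $\curl(v+v^3\nabla\eta)=\widehat\omega$. The material derivative is
\[
D_t=\pa_t+\V\cdot\nabla,\qquad \V=J^{-1}(\widehat v-\pa_t\eta\,e_3),
\]
and $\V^3=0$ on $z=0$. The equations in $\Omega$ are
\begin{equation}\label{flat}
D_tv+\tn q=0,\quad \div v=b\cdot\pa_zv,\quad \curl v=\omega+b\times\pa_zv,\quad D_t\omega=\omega\cdot\tn v.
\end{equation}
On $z=0$ write $v=(V,B)$, $\mathbf n=(-\nabla h,1)$ and $a=1-\tp_3q$. There $D_t=\pa_t+V\cdot\nabla$ and
\begin{equation}\label{flatbc}
q=h,\qquad D_th=B,\qquad D_tB=a-1 .
\end{equation}
The transport and divergence theorems read
\begin{equation}\label{ibp}
\frac d{dt}\int_\Omega Jf=\int_\Omega JD_tf,\qquad \int_\Omega J\,\tn\cdot X=\int_{\R^2}X\cdot\mathbf n .
\end{equation}
In particular $\int_\Omega J|v|^2+\int_{\R^2}h^2$ is conserved.

We write $\T$ for any matrix of operators whose entries are linear combinations of the following: extend evenly or oddly to $\R^3$, apply $\pa_i\pa_l\Delta^{-1}$, and restrict to $\Omega$. These operators are bounded on $W^{k,p}(\Omega)$, $1<p<\infty$, because horizontal derivatives commute with them and $\pa_z^2=\Delta-\Delta_x$. By interpolation they are bounded on $H^s(\Omega)$, $s\ge0$. Their kernels, with all derivatives, are $O(r^{-3})$ at distance $r\gtrsim1$ from the diagonal. The identity and the Leray projection $\mathbb P$ of $\Omega$ are of this form. By reflection,
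\begin{equation}\label{divcurl}
\nabla X=\T(\div X,\curl X)\qquad\text{if }\nabla X\in L^2\text{ and }X^3|_{z=0}=0.
\end{equation}

Since $\div\widehat v=0$ and $\widehat v^3|_{z=0}=\pa_th$, we have $\cL^*\widehat v=\Im u$ and $(1-\mathbb P)\widehat v=v_L$, where $v_L=\cL\Im u$. Note that $v_L^3=\pa_t\eta$. Define the rotational part by $w=\mathbb P(v+v^3\nabla\eta)$. Then
\begin{equation}\label{vdec}
v=v_L+w+\T(\nabla\eta\otimes v),\qquad \nabla w=\T\widehat\omega .
\end{equation}
At top order we use instead the variable and the field
\[
U=h+i\Lambda^{-1/2}B,\qquad v_B=\cL\Im U=v_L+\nabla\Lambda^{-1}\cH(V\cdot\nabla h).
\]
By \eqref{flat} and \eqref{divcurl},
\begin{equation}\label{vB}
\nabla(v-v_B)=\T(\omega,\ b\otimes\pa_zv).
\end{equation}
The field $X=\tn q+v\cdot\tn v$ satisfies $\div\widehat X=0$, and $q-\eta$ vanishes on $z=0$. Hence, with $F_q=\nabla q-\widehat X$,
\begin{equation}\label{qeq}
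\nabla(q-\eta)=\T F_q,\qquad \nabla^2(q-\eta)=\T\Big(\div\big(\nabla q-\widehat{\tn q}\big)-J\tr(\tn v)^2\Big).
\end{equation}
Here $F_q$ is a combination of $\nabla\eta\otimes\nabla q$ and $v\otimes\nabla v$, with coefficients depending smoothly on $\nabla\eta$.

Finally $\cL^*\nabla q=\Lambda^{1/2}h$. Differentiating $\Im u=\cL^*\widehat v$, and using \eqref{flatbc} for $U$, we obtain
\begin{align}
(\pa_t+i\Lambda^{1/2})u&=i\cL^*F_u,\qquad F_u=b\,\pa_zq-\V\cdot\nabla v+\pa_t(\widehat v-v),\label{ueq}\\
(\pa_t+i\Lambda^{1/2})U&=-V\cdot\nabla h+i\Lambda^{-1/2}\big(a-1+\Lambda h-V\cdot\nabla B\big).\label{Ueq}
\end{align}
The identity $\Im u=\cL^*\widehat v$ also gives $\|u\|_{H^{100}}\lesssim\|v\|_{H^N}+\|h\|_{H^N}$. By Bernstein's inequality,
\begin{equation}\label{trivial}
\sigma\lesssim\ve,\qquad \rho_\mu\lesssim\ve^2\mu^{-50},\qquad \A\lesssim\ve,\qquad \B^2\lesssim\ve^3.
\end{equation}

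\section{Elliptic estimates}\label{sec:ell}

\subsection{Estimates in $L^p$}
Let
\[
Y=(v,\nabla v,\nabla q,\nabla\eta,\pa_t\eta,\pa_tv,\nabla\pa_tv,\nabla\pa_tq,\nabla\pa_t\eta).
\]
Let $Y_L$ be the result of replacing $v,q,\pa_tv$ by $v_L,\eta,-\nabla\eta$, and let $Y_w=(w,\nabla w,0,\dots,0)$. Each component of $Y_L$ is a \emph{linear field}: it equals $\ell(D)\cH\Re u$ or $\ell(D)\cH\Im u$, with $\ell$ homogeneous of some degree $d\ge\frac12$. In $Y_L$ we have $d\le2$. The quantities $\nabla\eta\otimes v$, $F_q$, $\pa_tF_q$ and $F_u$ are smooth functions of $Y$ which vanish to second order at $Y=0$.

Put $k_\la(x)=\la^2\jb{\la x}^{-10}$. If $\ell$ is homogeneous of degree $d$, then by scaling
\begin{equation}\label{kernel}
|\ell(D)\cH P_\la f|\lesssim\la^de^{\la z/8}\,k_\la*|f| .
\end{equation}
Thus a linear field of degree $d$ is $O(\sigma)$ in $W^{k,6}(\Omega)$ if $k+d\le56$. It is also $O(\sigma)$ in $L^2_zL^6_x$ if $d\le56$.

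\begin{lemma}\label{Lp}
Let $\sigma_1=\sigma+\delta^{2/3}$. Then
\begin{gather}
\|w\|_{W^{2,\infty}}+\|\nabla w\|_{H^3}\lesssim\delta,\qquad \|w\|_{W^{60,6}}+\|\nabla w\|_{H^{60}}\lesssim\delta^{2/3},\label{wbd}\\
\|Y\|_{W^{53,6}}\lesssim\sigma_1,\qquad \|Y-Y_L-Y_w\|_{W^{53,3}}\lesssim\sigma_1^2,\qquad \|Y-Y_L\|_{W^{52,6}}\lesssim\e^{1/2}.\label{Ybd}
\end{gather}
\end{lemma}

\begin{proof}
We have $\|\omega\|_{H^{60}}\lesssim\|\omega\|_{L^2}^{2/5}\|\omega\|_{H^{100}}^{3/5}\lesssim\delta^{7/10}$. So \eqref{wbd} follows from $\nabla w=\T\widehat\omega$ and Sobolev embedding.

In $W^{55,6}$, the term $\T(\nabla\eta\otimes v)$ in \eqref{vdec} is $O(\ve\|v\|_{W^{55,6}})$ and can be absorbed. Hence $\|v\|_{W^{55,6}}\lesssim\sigma_1$, and by H\"older's inequality that term is $O(\sigma_1^2)$ in $W^{55,3}$. The same two steps, applied to the first equation in \eqref{qeq}, give the bounds for $\nabla q$ with $54$ derivatives. Those for $\pa_tv$ then follow from \eqref{flat}. Applied to $\nabla\pa_t(q-\eta)=\T\pa_tF_q$, they give the bounds for $\nabla\pa_tq$ with $53$ derivatives. The last inequality holds because $\sigma_1^2+\delta^{2/3}\lesssim\e^{1/2}$.
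\end{proof}

\subsection{Pointwise estimates}
The function $\A^2$ is a weight in the sense of Appendix \ref{app:w}, and we use \eqref{weight} freely. Suppose that $f$ is a function on $\R^2$ with $|\pa^\alpha f|\lesssim\A^j$ for $|\alpha|\le14$, where $j\in\{1,2\}$. Then \eqref{kernel} and \eqref{weight} give, for $\ell$ of degree $d$,
\begin{equation}\label{mult}
|\ell(D)\cH P_\la f(x-x',z)|\lesssim\la^{d-1/4}\jb\la^{-13}\jb{\min(\la,1)x'}^{10}\A(x)^j .
\end{equation}

\begin{lemma}\label{pw}
A linear field of degree at most $18$ is $O(\A\jb z^{-1/4})$. Moreover
\begin{align}
|\pa^\beta Y|+|\pa^\beta h|&\lesssim\A, &&|\beta|\le16,\label{pw1}\\
|\pa^\beta(v-v_L-w)|+|\pa^\beta\nabla(q-\eta)|+|\pa^\beta\nabla\pa_t(q-\eta)|&\lesssim\A^2, &&|\beta|\le14,\label{pw2}\\
|\pa^\beta\nabla(v_B-v_L)|+|\pa^\beta\nabla(v-v_B)|&\lesssim\A^2, &&|\beta|\le1.\label{pw3}
\end{align}
On the boundary, $|\pa^\alpha(a-1+\Lambda h)|\lesssim\A^2$ for $|\alpha|\le14$, and
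\begin{equation}\label{pw4}
|D_ta+\Lambda B|+|\div V+\Lambda B|+|\tp_3v\cdot\mathbf n-\Lambda B|\lesssim\A^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $k_\la\lesssim(\la^2+\la^{-1/4})K$. By Cauchy--Schwarz, $k_\mu*|u_\mu|\lesssim\mu^{-19}\A$, and $k_\la*|u_1|\lesssim\la^{-1/8}\A$ for $\la\lesssim1$. Summing \eqref{kernel} proves the first claim, and the bound for $h$ follows in the same way. By \eqref{Ybd}, $\|Y-Y_L\|_{W^{16,\infty}}\lesssim\e^{1/2}\le\A$. This proves \eqref{pw1}.

For \eqref{pw2} it suffices to show that $|\pa^\beta\T F|\lesssim\A^2$ when $F=c(Y)\,Y\otimes Y$ with $c$ smooth. The part $F_2=c(Y)(Y-Y_L)\otimes(Y-Y_L)$ is $O(\e)$ in $W^{16,3}$, so it is handled by Sobolev embedding. The remainder $F_1=F-F_2$ is $O(\A^2\jb z^{-1/4})$ together with $16$ derivatives. Fix $(x,z)$, and split $F_1$ smoothly into a piece supported in the unit ball around this point and a piece which vanishes near it. The first piece is $O(\A(x)^2)$ in $H^{16}$, and we use Sobolev embedding again. The second contributes at most a constant times
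\[
\int_\Omega\frac{\A(x')^2\jb{z'}^{-1/4}}{(\jb{x-x'}+|z-z'|)^3}\,dx'dz'\lesssim K*\A^2(x)\lesssim\A(x)^2.
\]

The bound for $v_B-v_L$ follows from \eqref{mult} with $f=V\cdot\nabla h$. The bound for $v-v_B$ then follows from \eqref{pw2} and $\|w\|_{W^{2,\infty}}\lesssim\delta\le\A^2$. Finally, $a-1+\Lambda h$ is the trace of $b^3\pa_zq-\pa_z(q-\eta)$, and $\pa_zv_B^3=-\pa_1v_B^1-\pa_2v_B^2=\Lambda B$ on $z=0$. So the boundary estimates follow from \eqref{pw1}--\eqref{pw3}.
\end{proof}

\subsection{Estimates at top order}
For $f$ on $\Omega$ or on $\R^2$, $s\ge0$ and an integer $j\ge1$, we write
\[
f\in\cO_j^s\qquad\text{if}\qquad |f|\lesssim\A^j\quad\text{and}\quad\|\A^{2-j}f\|_{H^s}\lesssim\B .
\]
Thus $\cO^s_{j+1}\subset\cO^s_j$. Apply the Moser inequalities \eqref{moser} on each column and sum with \eqref{loc}. We find that $\cO_i^s\cdot\cO_j^s\subset\cO^s_{i+j}$, that smooth functions vanishing at $0$ act on $\cO^s_1$, and that
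\begin{equation}\label{graded}
\Big\|\A^{2-\sum j_i}\prod\pa^{\beta_i}f_i\Big\|_{L^2}\lesssim\B\qquad\text{if }f_i\in\cO^s_{j_i}\text{ and }\sum|\beta_i|\le s.
\end{equation}
In the same way,
\begin{equation}\label{tame}
\|fg\|_{H^s}\lesssim\|\A f\|_{H^s}+\|\A g\|_{H^s}\qquad\text{if }|f|+|g|\lesssim\A.
\end{equation}
Let $\zeta=\nabla\Lambda^{-1}\eta$. This field is free of divergence and curl, and $\pa_t\zeta=v_L$, $\zeta^3=\eta$.

\begin{lemma}\label{top}
We have $v\in\cO_1^N$, and $\nabla\eta,\nabla\zeta,\nabla q,\nabla v_B,\pa_t\eta\in\cO_1^{N-1}$. Moreover
\begin{equation}\label{top2}
\nabla(v-v_B)\in\cO_2^{N-1},\qquad\nabla(v_B-v_L)\in\cO_2^{N-2},\qquad\nabla(q-\eta)\in\cO_2^{N-1/2},
\end{equation}
and $\|a-1+\Lambda h\|_{H^{N-1}}\lesssim\B$. If $\alpha$ is a horizontal multi-index with $|\alpha|=N-1$, then
\begin{equation}\label{top3}
\big\|[\pa^\alpha,v^1]\pa_1\eta+[\pa^\alpha,v^2]\pa_2\eta\big\|_{H^1(\Omega)}+\big\|[\pa^\alpha,V]\cdot\nabla B\big\|_{L^2}\lesssim\B .
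\end{equation}
\end{lemma}

\begin{proof}
All the pointwise bounds are in Lemma \ref{pw}. Lemma \ref{wlem}(b) gives $\nabla\eta,\nabla\zeta\in\cO_1^{N-1/2}$ and $\nabla v_B\in\cO_1^{N-1}$. By \eqref{vB} and \eqref{tame},
\[
\|\nabla(v-v_B)\|_{H^{N-1}}\lesssim\delta^{1/2}+\B+\|\A\nabla v\|_{H^{N-1}}\lesssim\B+\ve\|\nabla(v-v_B)\|_{H^{N-1}},
\]
and we absorb the last term.

Next, $\|\sum\rho_\mu\|_{L^3}\lesssim\sigma^2$, so $\|\A f\|_{L^2(\Omega)}\lesssim\e^{1/2}\|f\|_{L^2}+\sigma\|f\|_{L^2_zL^3_x}$. By interpolation, $\|v_L\|_{L^2_zL^3_x}\lesssim\sigma^{1/2}$ and $\|w\|_{L^2_zL^3_x}\lesssim\|w\|_{L^2}^{2/3}\|\nabla w\|_{L^2}^{1/3}\lesssim\delta^{1/3}$. So $\A v_L$ and $\A w$ are $O(\e^{1/2})$ in $L^2$. Also $\|\nabla\eta\otimes v\|_{L^2}\lesssim\B$, and \eqref{vdec} now shows that $v\in\cO_1^N$. Taking traces gives $V\cdot\nabla h\in\cO_2^{N-1}$. This yields the claims for $v_B-v_L$ and for $\pa_t\eta=v_L^3$.

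The two equations \eqref{qeq}, together with \eqref{tame}, give
\[
\|\nabla(q-\eta)\|_{H^{N-1/2}}\lesssim\B+\|\A\nabla q\|_{H^{N-1/2}}\lesssim\B+\ve\|\nabla(q-\eta)\|_{H^{N-1/2}}.
\]
We absorb again, and the bound for $a$ follows from the trace theorem. Finally, \eqref{top3} is \eqref{graded} for the factors $\nabla v,\nabla\eta$ with $s=N-1$, and for the factors $\nabla V,\nabla B$ with $s=N-2$.
\end{proof}

\section{Energy estimates}\label{sec:en}

\subsection{Construction of the weights}

\begin{lemma}\label{ghost}
For each $\mu$ there is a Lipschitz function $m_\mu\ge0$ on $[0,T]\times\R^2$ such that, for almost every $t$, $\phi_\mu=-\pa_tm_\mu$ is a weight and
\[
\rho_\mu\lesssim\phi_\mu,\qquad|\nabla m_\mu|\le8\mu^{1/2}\phi_\mu,\qquad m_\mu+\phi_\mu\lesssim\ve^2\mu^{-50}.
\]
\end{lemma}

\begin{proof}
Let $c_\mu=\frac18\mu^{-1/2}$ and
\[
\widetilde m(t,x)=\sup\Big\{\int_t^T\rho_\mu(s,\gamma(s))\,ds:\ \gamma(t)=x,\ |\gamma'|\le c_\mu\Big\}.
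\]
By \eqref{curve}, $\widetilde m\lesssim\ve^2\mu^{-50}$. Translating the curves and using $|\nabla\rho_\mu|\lesssim\rho_\mu$ gives the same bound for its Lipschitz constant in $x$. Splitting a curve at time $t+s$ gives
\[
0\le\widetilde m(t,x)-\widetilde m(t+s,x)\le s\big(\|\rho_\mu\|_{L^\infty}+c_\mu\|\nabla\widetilde m\|_{L^\infty}\big)\lesssim s\,\ve^2\mu^{-50}.
\]
For every unit vector $\theta$,
\[
\widetilde m(t,x)\ge\int_0^s\rho_\mu(t+s',x+s'c_\mu\theta)\,ds'+\widetilde m(t+s,x+sc_\mu\theta).
\]
Hence $-\pa_t\widetilde m\ge\rho_\mu+c_\mu|\nabla\widetilde m|$ almost everywhere. Now take $m_\mu=K*\widetilde m$.
\end{proof}

Define $W_\kappa=P_{>\kappa}\Lambda^NU$. The main estimate of this section is the following.

\begin{prop}\label{wen}
There is a dyadic constant $C_0\ge32$ with the following property. Let $m(t,x)$ be Lipschitz, with $0\le m\le1$. Suppose that for almost every $t$ the function $\phi=-\pa_tm$ is a weight, $\phi\le1$ and $|\nabla m|\le8\mu^{1/2}\phi$. Then, with $\kappa=C_0\mu$,
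\begin{equation}\label{wenest}
\int_0^T\|\phi^{1/2}W_\kappa\|_{L^2}^2dt\lesssim\ve_0^2+\mu^2\Big(\ve^3+\int_0^T\B^2dt\Big).
\end{equation}
If $m\equiv1$ and $\mu=1$, the right side also bounds $\sup_{[0,T]}\|W_\kappa\|_{L^2}^2$.
\end{prop}

The proof occupies the next two subsections. There we write $W=W_\kappa$ and $\G=\|\phi^{1/2}W\|_{L^2}$, and repeated indices $j,k,l$ are summed over $\{1,2\}$. Since $|v|\lesssim\A$, the hypothesis on $\nabla m$ implies
\begin{equation}\label{Dtm}
D_tm\le-\tfrac12\phi+C\mu\A^2\phi .
\end{equation}

\subsection{The energy identity}
Note that $\Lambda^{N-1}=\Delta_x^{50}$ is a differential operator. Put
\[
Z_j=P_{>\kappa}\pa_j\Lambda^{N-1},\qquad R_j=\pa_j\Lambda^{-1},\qquad \cC_j(f,g)=Z_j(fg)-fZ_jg-gZ_jf .
\]
We write $\mathcal R$ for any term with $\|\A^{-1}\mathcal R\|_{L^2}\lesssim\B$.

\begin{lemma}\label{chain}
Let $X,X^\flat$ be vector-valued functions on $\Omega$ or $\R^2$ with $|X|\lesssim\A$, $\nabla_xX\in\cO_1^{N-2}$ and $\nabla_x(X-X^\flat)\in\cO_2^{N-2}$. Let $\F$ be smooth, with quadratic Taylor term $\sum c_{\alpha\beta}X_\alpha X_\beta$. Then, uniformly in $\kappa$,
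\[
Z_j\F(X)=\F'(X)Z_jX+\sum c_{\alpha\beta}\,\cC_j(X_\alpha^\flat,X^\flat_\beta)+\mathcal R,\qquad\|\cC_j(X^\flat_\alpha,X^\flat_\beta)\|_{L^2}\lesssim\B .
\]
\end{lemma}

\begin{proof}
Write $Z_j=P_{>\kappa}Z'$, where $Z'$ is a differential operator of order $N$. Then
\[
Z_j\F(X)-\F'(X)Z_jX=P_{>\kappa}\big(Z'\F(X)-\F'(X)Z'X\big)+[P_{>\kappa},\F'(X)]Z'X.
\]
The expression in parentheses is a sum of terms $\F^{(n)}(X)\prod_{i=1}^n\pa^{\beta_i}\nabla_xX$ with $n\ge2$ and $\sum|\beta_i|=N-n$. We estimate these by \eqref{graded}, and the commutator by Lemma \ref{wlem}(c) with $d=0$.

If $\F$ vanishes to third order, then $|\F''(X)|\lesssim\A$ and $|\nabla_x\F'(X)|\lesssim\A^2$, so the result is $\mathcal R$. For the product of two functions with $\nabla_xf\in\cO^{N-2}_i$ and $\nabla_xg\in\cO_{i'}^{N-2}$, the same identity gives $\|\A^{2-i-i'}\cC_j(f,g)\|_{L^2}\lesssim\B$. This bounds the quadratic term, and allows us to replace $X$ by $X^\flat$ in it.
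\end{proof}

The good unknowns are
\[
\dot v_j=Z_jv-Z_j\eta\,\tp_3v,\qquad\dot q_j=Z_jq-Z_j\eta\,\tp_3q,\qquad\dot h_j=Z_jh=R_j\Re W.
\]
By Lemma \ref{top}, $\A\dot v_j$, $\A\dot q_j$, $\A\dot h_j$ and $\A W$ are $O(\B)$ in $L^2$, and
\begin{equation}\label{approx}
\|\dot v_j-Z_jv_B\|_{L^2}+\|\dot q_j-Z_j\eta\|_{L^2}\lesssim\B,\qquad Z_jv_B=\cL R_j\Im W,\qquad Z_j\eta=\cH R_j\Re W.
\end{equation}
Apply $Z_j$ to the first two equations in \eqref{flat} and to $D_th=B$. In $\Omega$ we use Lemma \ref{chain} with
\[
X=(v,\nabla v,\nabla q,\nabla\eta,\pa_t\eta),\qquad X^\flat=(v_B,\nabla v_B,\nabla\eta,\nabla\eta,v_B^3),
\]
and on the boundary with $X=(V,\nabla h)$ and $X^\flat=(v_B^1,v_B^2,\nabla h)$. Its hypotheses hold by Lemmas \ref{pw} and \ref{top}. The terms $\F'(X)Z_jX$ form the linearized equations. To write these, use that the linearization of $\tp_if$ in the direction $(Z_jf,Z_j\eta)$ is $\tp_i(Z_jf-Z_j\eta\,\tp_3f)+Z_j\eta\,\tp_3\tp_if$. We get
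\begin{equation}\label{lin}
\begin{aligned}
D_t\dot v_j+\tn\dot q_j&=F_j, & \tn\cdot\dot v_j&=G_j&&\text{in }\Omega,\\
D_t\dot h_j-\dot v_j\cdot\mathbf n&=H_j, & \dot q_j&=a\dot h_j&&\text{on }z=0,
\end{aligned}
\end{equation}
where
\begin{align*}
F_j&=-\dot v_j\cdot\tn v-\cC_j(v_B^k,\pa_kv_B)+\cC_j(\pa_z\eta,\nabla\eta)+\mathcal R,\\
G_j&=\textstyle\sum_{i=1}^3\cC_j(\pa_i\eta,\pa_zv_B^i)+\mathcal R,\\
H_j&=(\tp_3v\cdot\mathbf n)\dot h_j-\cC_j(v_B^k,\pa_kh)+\mathcal R .
\end{align*}

We now define the energy. Let
\[
\Gamma^{jk}[f]=\tfrac12\delta^{jk}\Lambda f+(2N+\tfrac12)\pa_j\pa_k\Lambda^{-1}f,\qquad g^{jk}=m\big(\delta^{jk}+\Gamma^{jk}[h]\big),
\]
\[
E=\frac12\int_\Omega Jg^{jk}\dot v_j\cdot\dot v_k+\frac12\int_{\R^2}a\,g^{jk}\dot h_j\dot h_k .
\]
The constants in $\Gamma$ are chosen to produce the cancellation in Lemma \ref{symbol}. By Lemma \ref{pw} and \eqref{mult},
\[
|\Gamma[h]|+|\nabla\Gamma[h]|+|J-1|+|a-1|\lesssim\A,\qquad D_t\Gamma[h]=\Gamma[B]+O(\A^2).
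\]
In particular $E\ge0$ and $E(0)\lesssim\ve_0^2$. From \eqref{ibp} and \eqref{lin},
\begin{equation}\label{dE}
\begin{aligned}
E'={}&\int_\Omega J\Big(\tfrac12D_tg^{jk}\,\dot v_j\cdot\dot v_k+\pa_lg^{jk}\,\dot v_k^l\dot q_j+g^{jk}(F_j\cdot\dot v_k+G_j\dot q_k)\Big)\\
&+\int_{\R^2}\Big(\tfrac12\big(D_t(ag^{jk})+ag^{jk}\div V\big)\dot h_j\dot h_k+ag^{jk}H_j\dot h_k\Big).
\end{aligned}
\end{equation}

Consider first the terms in which $m$ is differentiated. Let $\mathcal Q=\|\phi^{1/2}\dot v\|_{L^2}^2+\|\phi^{1/2}\dot h\|_{L^2}^2$. By \eqref{Dtm}, these terms sum to at most
\[
-\tfrac18\mathcal Q+C\mu\B^2+C\mu^{1/2}\mathcal Q^{1/2}\|\phi^{1/2}\dot q\|_{L^2}.
\]
We have $Z_j\eta=\cH P_{>\kappa/2}\dot h_j$, and the symbol of $\kappa^{1/2}P_{>\kappa/2}$ is bounded in $S^{1/2}$. So Lemma \ref{wlem}(b) and \eqref{approx} give $\|\phi^{1/2}\dot q\|_{L^2}\lesssim\kappa^{-1/2}\mathcal Q^{1/2}+\B$. We now fix $C_0$ large, so that the sum is at most $-\frac1{16}\mathcal Q+C\mu\B^2$. Moreover $\Re W=-R_j\dot h_j$ and $\Im W=-R_j\cL^*Z_jv_B$. Hence Lemma \ref{wlem}(a), the dual of (b) and \eqref{approx} give $\G^2\lesssim\mathcal Q+\B^2$. Likewise,
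\begin{equation}\label{coer}
\|W\|_{L^2}^2\lesssim E+\B^2\qquad\text{if }m\equiv1.
\end{equation}

In the other terms of \eqref{dE} we replace each undifferentiated $J$, $a$ and $\delta^{jk}+\Gamma^{jk}[h]$ by $1$, $1$ and $\delta^{jk}$. We also replace $D_t\Gamma[h]$ by $\Gamma[B]$ and $\tn v$ by $\nabla v_B$, and we drop the terms $\mathcal R$. Each of these steps costs $O(\B^2)$. By \eqref{pw4}, the terms containing $D_ta$, $\div V$ and $\tp_3v\cdot\mathbf n$ cancel up to $O(\B^2)$. Using \eqref{approx}, we are left with
\[
\int_\Omega m\,(F_j^\flat\cdot Z_jv_B+G_j^\flat Z_j\eta)+\int_{\R^2}mH_j^\flat Z_jh+O(\B^2),
\]
where
\begin{align*}
F_j^\flat&=-Z_jv_B\cdot\nabla v_B-\cC_j(v_B^k,\pa_kv_B)+\tfrac12\Gamma^{jk}[B]Z_kv_B+\cC_j(\pa_z\eta,\nabla\eta),\\
G_j^\flat&=\textstyle\sum_{i=1}^3\cC_j(\pa_i\eta,\pa_zv_B^i)+\pa_l\Gamma^{jk}[h]Z_kv_B^l,\\
H_j^\flat&=-\cC_j(v_B^k,\pa_kh)+\tfrac12\Gamma^{jk}[B]Z_kh
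\end{align*}
are $O(\B)$ in $L^2$. Finally, we commute $m$ with $\cL R_jP_{>16}$, $\cH R_jP_{>16}$ and $R_jP_{>16}$. For fixed $z$ their symbols are $O(e^z)$ in $S^1$, so by Lemma \ref{wlem}(c) this costs $O(\mu^{1/2}\B\G)$. With $\Psi=mW$ and $\Psi_j=R_jP_{>16}\Psi$, we have proved that for some $c_0>0$
\begin{equation}\label{dE2}
E'+c_0\G^2\le\mathcal I+C\mu\B(\B+\G),
\end{equation}
\[
\mathcal I=\int_\Omega\big(F_j^\flat\cdot\cL\Im\Psi_j+G_j^\flat\,\cH\Re\Psi_j\big)+\int_{\R^2}H_j^\flat\Re\Psi_j .
\]

\subsection{The cubic terms}
We use the terminology of Appendix \ref{app:m}, and write $f_+=f$, $f_-=\bar f$. After integration in $z$, $\mathcal I$ is a sum, over signs and dyadic blocks, of trilinear forms in
\[
P_{\la_1}U_{\pm_1},\qquad P_{\la_2}U_{\pm_2},\qquad P_{\la_3}\Psi_{\pm_3}.
\]
We label the first two factors so that $\la_1\le\la_2$. Then $\la_3\ge32$, $\la_2\ge4$ and $\la_3\lesssim\la_2\lesssim\jb{\la_1}\la_3$. Let $\Sigma$ be the symbol on such a block, and let $\Phi=\sum_i\pm_i|\xi_i|^{1/2}$.

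\begin{lemma}\label{symbol}
The quotient $\Sigma/\Phi$ has size $\mu^{1/2}\la_1\jb{\la_1}\la_2^{N-1/2}$.
\end{lemma}

\begin{proof}
As a multiplier applied to $U$, $v_B$ has degree $\frac12$. Similarly $\nabla\eta$ and $\Gamma[h]$ have degree $1$, and $\nabla v_B$ and $\Gamma[B]$ have degree $\frac32$. The integration in $z$ produces the reciprocal of $|\xi_1|+|\xi_2|+|\xi_3|$, with the frequency of $\Gamma$ omitted when $\Gamma$ is present. This factor has size $\la_2^{-1}$. The symbol $Z_j(\xi_1+\xi_2)-Z_j(\xi_1)-Z_j(\xi_2)$ of $\cC_j$ has size $\la_1\la_2^{N-1}$. Every term in $\mathcal I$ has total degree $N+\frac32$.

If $\la_1\sim\la_2$, then $\Sigma$ has size $\la_2^{N+3/2}$. By Lemma \ref{phase}, $1/\Phi$ has size $1$, which suffices.

Now let $\la_1\ll\la_2$. Each term has size $\la_1^d\la_2^{N+3/2-d}$ with $d=\frac32$ or $d\ge2$, and $1/\Phi$ has size $\la_1^{-1/2}$. This suffices if $d\ge2$ or if $\la_2\lesssim\kappa$. So let $\la_2\gg\kappa$, in which case the cutoffs at the high frequencies equal one. We have $d=\frac32$ only in the first three terms of $F_j^\flat$ and in the two terms of $H_j^\flat$, and only when the low frequency falls on $\nabla v_B$ (in the first term), on $v_B^k$ or on $\Gamma[B]$. Up to terms with $d\ge2$, we may replace $\xi_3$ by $-\xi_2$, the denominator by $2|\xi_2|$, and the symbol of $\cC_j$ by $\xi_1\cdot\nabla Z_j(\xi_2)$.

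We compute what remains. Let $\theta=\xi_2/|\xi_2|$, regard $S_{kl}=\pa_k\pa_l\Lambda^{-1}B$ as the low frequency factor, and put $S_\theta=S_{kl}\theta_k\theta_l$. On $z=0$, the symmetric matrix $\nabla v_B$ has horizontal block $S$ and last diagonal entry $\Lambda B=-\tr S$. The symbol of $\cL$ at $\xi_2$ is $|\xi_2|^{1/2}e^{z|\xi_2|}(i\theta,1)$. So the integral in $z$ of the two high frequency velocities gives the matrix $\frac12(i\theta,1)\otimes(-i\theta,1)$. Also $\overline{Z_j(\xi_2)}\,\nabla Z_j(\xi_2)=N|\xi_2|^{2N-1}\theta$. Hence the coefficient of $\Im U\,\Im\Psi$ is $|\xi_2|^N$ times
\[
-\tfrac12(S_\theta-\tr S)-NS_\theta+\big((N+\tfrac14)S_\theta-\tfrac14\tr S\big)=\tfrac14(\tr S-S_\theta),
\]
and the coefficient of $\Re U\,\Re\Psi$ is $|\xi_2|^N$ times
\[
-NS_\theta+\big((N+\tfrac14)S_\theta-\tfrac14\tr S\big)=-\tfrac14(\tr S-S_\theta).
\]
Since $\Re U\Re\Psi-\Im U\Im\Psi=\frac12(U\Psi+\bar U\bar\Psi)$, these terms occur only with $\pm_2=\pm_3$. In that case $1/\Phi$ has size $\la_2^{-1/2}$, and the quotient has size $\la_1^{3/2}\la_2^{N-1/2}$.
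\end{proof}

This gain of half a derivative means that the equations for the high frequency factors are needed only in $H^{-1/2}$. For a function $f$ on $\R^2$ set
\[
c_\la[f]=\|\A P_\la f\|_{L^2}+\la^{-1/2}\|(D_t+i\Lambda^{1/2})P_\la f\|_{L^2}.
\]

\begin{lemma}\label{high}
We have $\sum_{\la\ge4}c_\la[W_1]^2\lesssim\B^2$ and $\sum_{\la\ge4}c_\la[\Psi]^2\lesssim\mu(\B+\G)^2$.
\end{lemma}

\begin{proof}
Let $h'=\Lambda^{N-1}h$ and $B'=\Lambda^{N-1}B$. By \eqref{flatbc}, Lemma \ref{top} and the trace theorem,
\[
\|D_th'-B'\|_{H^{1/2}}+\|D_tB'+\Lambda h'\|_{L^2}\lesssim\B .
\]
We have $W_\kappa=P_{>\kappa}\Lambda h'+iP_{>\kappa}\Lambda^{1/2}B'$. By Lemma \ref{wlem}(c), the commutators of these two multipliers with $V\cdot\nabla$ contribute $O(\B)$ in $L^2$. Thus $\|(D_t+i\Lambda^{1/2})W_\kappa\|_{H^{-1/2}}\lesssim\B$ for every $\kappa\ge1$.

Let $\ell\in S^{1/2}$ equal $|\xi|^{1/2}$ for $|\xi|\ge1$. Then
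\[
(D_t+i\ell(D))\Psi=m(D_t+i\Lambda^{1/2})W+(D_tm)W+i[\ell(D),m]W .
\]
Since $|D_tm|+|\nabla m|\lesssim\mu^{1/2}\phi$, this is $O(\mu^{1/2}(\B+\G))$ in $H^{-1/2}$. To pass to the dyadic pieces, use Lemma \ref{wlem}(a) and the bound $\|[P_\la,V]\cdot\nabla f\|_{L^2}\lesssim\|\A f\|_{L^2}$ from Lemma \ref{wlem}(c).
\end{proof}

\begin{proof}[Proof of Proposition \ref{wen}]
On each block let $f_1=P_{\la_1}U_{\pm_1}$, $f_2=P_{\la_2}(W_1)_{\pm_2}$ and $f_3=P_{\la_3}\Psi_{\pm_3}$. Consider the trilinear form in $f_1,f_2,f_3$ with symbol $i\Sigma/(|\xi_2|^N\Phi)$. This symbol has size $M=\mu^{1/2}\la_1\jb{\la_1}\la_2^{-1/2}$. By \eqref{kerrep} the form equals
\begin{equation}\label{block}
\iiint\mathcal K(y_1,y_2)f_1(x-y_1)f_2(x-y_2)f_3(x)\,dx\,dy_1dy_2,
\end{equation}
where $\iint|\mathcal K|\jb{\min(\la_1,1)y_1}^{10}\jb{\la_3y_2}^{10}\lesssim M$. Let $\mathcal J$ be the sum of all these forms.

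By \eqref{Ueq}, Lemma \ref{pw} and \eqref{mult},
\begin{equation}\label{low}
\frac{(|f_1|+|\nabla f_1|)(x-y_1)}{\A(x)}+\frac{|(\pa_t\pm_1i\Lambda^{1/2})f_1(x-y_1)|}{\A(x)^2}\lesssim\la_1^{-3/4}\jb{\la_1}^{-10}\jb{\min(\la_1,1)y_1}^{10}.
\end{equation}
In particular $|\mathcal J|\lesssim\mu^{1/2}\ve\|W_1\|_{L^2}\|\Psi\|_{L^2}\lesssim\mu^{1/2}\ve^3$.

Differentiate \eqref{block} in time, using $\frac d{dt}\int F\,dx=\int(D_tF+F\div V)\,dx$. The linear parts of the equations for $f_1,f_2,f_3$ reproduce the corresponding block of $\mathcal I$. The remaining terms are obtained from \eqref{block} by one of the following changes:
\begin{enumerate}
\item $f_1(x-y_1)$ is replaced by $\big(\pa_t\pm_1i\Lambda^{1/2}+V(x)\cdot\nabla+\div V(x)\big)f_1(x-y_1)$;
\item $f_2(x-y_2)$ is replaced by $(V(x)-V(x-y_2))\cdot\nabla f_2(x-y_2)$;
\item $f_n$ is replaced by $(D_t\pm_ni\Lambda^{1/2})f_n$, for $n=2$ or $n=3$.
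\end{enumerate}
In cases (1) and (2) there are two factors of $\A$, and we attach one to each high frequency function. In case (2) we use
\[
|V(x)-V(x-y_2)|\lesssim|y_2|\jb{y_2}^2\A(x-y_2),\qquad\la_2|y_2|\lesssim\jb{\la_1}\jb{\la_3y_2}.
\]
In case (3) we attach the factor $\A$ from $f_1$ to the other high frequency function, and we lose at most $\la_2^{1/2}$. By \eqref{low} and Cauchy--Schwarz, every remaining term is therefore bounded by a constant times
\[
\mu^{1/2}\la_1^{1/4}\jb{\la_1}^{-8}c_{\la_2}[W_1]\,c_{\la_3}[\Psi].
\]
Summing with Lemma \ref{high} gives $|\mathcal J'-\mathcal I|\lesssim\mu\B(\B+\G)$. By \eqref{dE2},
\[
(E-\Re\mathcal J)'+\tfrac12c_0\G^2\lesssim\mu^2\B^2 .
\]
We integrate in time. For the last assertion of the proposition we also use \eqref{coer} and \eqref{trivial}.
\end{proof}

\subsection{Proof of Proposition \ref{enprop}}\label{sec:enproof}
By \eqref{loc},
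\[
\B^2\lesssim\e+\sum_\mu\big(\|\rho_\mu^{1/2}h\|_{H^N}^2+\|\rho_\mu^{1/2}B\|_{H^{N-1/2}}^2\big).
\]
In each term we split $h$ and $B$ at the frequency $\kappa=C_0\mu$. By Lemma \ref{wlem}(a), the high parts contribute $O(\|\rho_\mu^{1/2}W_\kappa\|_{L^2}^2)$. For the low parts $f=P_{\le\kappa}(h,B)$, note that $\|(h,B)\|_{W^{50,6}}\lesssim\sigma_1$ by \eqref{Ybd}. Hence
\[
\|\rho_\mu^{1/2}f\|_{H^N}^2\lesssim\|\rho_\mu\|_{L^3}\|f\|_{W^{N,6}}\|f\|_{H^N}\lesssim\mu^{-72}\sigma^2\cdot\mu^{51}\sigma_1\cdot\mu\lesssim\mu^{-20}\e .
\]
Apply Proposition \ref{wen} to $m=m_\mu/(C\ve^2\mu^{-50})$, with $m_\mu$ from Lemma \ref{ghost}. This gives
\[
\int_0^T\B^2dt\lesssim\ve^3+\sum_\mu\ve^2\mu^{-48}\Big(\ve^2+\int_0^T\B^2dt\Big),
\]
and so $\int_0^T\B^2dt\lesssim\ve^3$.

The case $m\equiv1$ now gives $\|W_{C_0}\|_{L^2}\lesssim\ve_0+\ve^{3/2}$. Conservation of energy gives $\|v\|_{L^2}+\|u\|_{L^2}\lesssim\ve_0$. Since $B=\Lambda^{1/2}\Im u+V\cdot\nabla h$, it follows that $\|h\|_{H^N}+\|B\|_{H^{N-1/2}}\lesssim\ve_0+\ve^{3/2}$. Finally, $\|\nabla v\|_{H^{N-1}}\lesssim\|B\|_{H^{N-1/2}}+\B$ by \eqref{top2}, and $\B\lesssim\ve^{3/2}$. \qed

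\subsection{Proof of Proposition \ref{vortprop}}\label{sec:vort}
We first show that
\begin{equation}\label{disp}
\|\pa^\gamma v-D_t\pa^\gamma\zeta\|_{L^2(\Omega)}\lesssim\B,\qquad|\gamma|=N.
\end{equation}
For horizontal $\alpha$ with $|\alpha|=N-1$, let
\[
X=\pa^\alpha v-D_t\pa^\alpha\zeta-\big([\pa^\alpha,v^1]\pa_1\eta+[\pa^\alpha,v^2]\pa_2\eta\big)e_3 .
\]
Since $D_th=B$, $X^3$ vanishes on $z=0$. By \eqref{flat} and Lemma \ref{top}, $\div v$ and $\curl v$ are $O(\B)$ in $H^{N-1}$, and $[\nabla,D_t]\pa^\alpha\zeta$ is $O(\B)$ in $L^2$. So \eqref{top3} and \eqref{divcurl} give $\|\nabla X\|_{L^2}\lesssim\B$. This proves \eqref{disp} when $\gamma$ contains at most one vertical derivative. The general case follows by induction on the number of vertical derivatives, because $\pa_z$ of a vector field is a combination of its horizontal derivatives, its divergence and its curl.

Let $s\in\{3,N-1\}$ and $|\beta|\le s$. Differentiating the vorticity equation gives
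\begin{equation}\label{dvort}
D_t\pa^\beta\omega=\sum\pa^\gamma M\,\pa^{\gamma'}\omega,\qquad|\gamma|+|\gamma'|=|\beta|,
\end{equation}
where constant coefficients and components are suppressed. Here $M$ is $\tp_iv^l$ or $\pa_i\V^l$ with $1\le i,l\le3$, and $\gamma'\ne0$ in the second case. To each $M$ we associate $\Xi=\pa_i\zeta^l$, except that $\Xi=0$ if $M=\pa_i\V^3$. In all cases $R=M-\pa_t\Xi$ equals $\pa_i(v-v_L)^l$ up to nonlinear terms. By Lemmas \ref{pw} and \ref{top},
\begin{equation}\label{Rbd}
\begin{gathered}
R\in\cO_2^{N-2},\qquad\Xi,\tn v\in\cO_1^{N-1},\qquad\nabla\Xi,\nabla\V\in\cO_1^{N-2},\\
|\pa^\gamma(R-\pa_iw^l)|\lesssim\A^2\quad\text{for }|\gamma|\le3.
\end{gathered}
\end{equation}
Define $\omega_\beta=\pa^\beta\omega-\sum\pa^\gamma\Xi\,\pa^{\gamma'}\omega$, with the same coefficients as in \eqref{dvort}. Then
\begin{equation}\label{dvort2}
D_t\omega_\beta=\sum\big(\pa^\gamma R-\V\cdot\nabla\pa^\gamma\Xi\big)\pa^{\gamma'}\omega-\sum\pa^\gamma\Xi\,D_t\pa^{\gamma'}\omega,
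\end{equation}
and we insert \eqref{dvort} into the last sum.

On the columns $Q_n$ of Appendix \ref{app:w}, put $o_n=\|\omega\|_{H^s(Q_n)}$. We claim that
\begin{equation}\label{col}
\|\omega_\beta-\pa^\beta\omega\|_{L^2(Q_n)}\lesssim\ve o_n+\delta r_n,\qquad\|D_t\omega_\beta\|_{L^2(Q_n)}\lesssim\A(n)^2o_n+\delta r_n',
\end{equation}
where $r_n=r_n'=0$ if $s=3$, while $r_n=\|\nabla\zeta\|_{H^{N-1}(Q_n)}$ and $\|r'\|_{\ell^2}\lesssim\B$ if $s=N-1$.

For $s=3$ all coefficients are bounded pointwise, except $\pa^\gamma\nabla w$. The terms containing it are $O(\|\nabla w\|_{H^3}o_n)$, and $\|\nabla w\|_{H^3}\lesssim\delta\le\A^2$.

For $s=N-1$ we use \eqref{moser}, \eqref{Rbd} and $\|\omega\|_{W^{1,\infty}}\lesssim\delta$. Whenever $\omega$ is differentiated, we regard $\nabla\omega$ as the factor in \eqref{moser}, so that at most $N-2$ derivatives remain to be distributed. This covers every term except those in the first sum of \eqref{dvort2} with $|\gamma|=N-1$. These equal $(\pa^\gamma\tn v-D_t\pa^\gamma\nabla\zeta)\,\omega$, and they are $O(\delta\B)$ in $L^2$ by \eqref{disp}. This proves \eqref{col}.

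Now let $m=\sum_\mu m_\mu$. By Lemma \ref{ghost} and the inequality \eqref{Dtm} for each $m_\mu$,
\[
0\le m\lesssim\ve^2,\qquad D_tm\le-c_1\A^2+C\e
\]
for some $c_1>0$. Set
\[
E_s=\sum_{|\beta|\le s}\int_\Omega J(1+\ve^{-1}m)|\omega_\beta|^2,\qquad\mathcal Q_s=\sum_{|\beta|\le s}\|\A\omega_\beta\|_{L^2}^2 .
\]
By \eqref{ibp} and \eqref{col},
\[
E_s'\le-c_2\ve^{-1}\mathcal Q_s+C\Big(\ve^{-1}\e E_s+\mathcal Q_s+\delta^2\sum_n\A(n)^2r_n^2+\delta\|r'\|_{\ell^2}E_s^{1/2}\Big)
\]
with $c_2>0$. For small $\ve$, the first term absorbs $C\mathcal Q_s$.

For $s=3$ we have $E_3\approx\|\omega\|_{H^3}^2$ and $E_3'\lesssim\ve^{-1}\e E_3$. Gr\"onwall's inequality gives the first claim of the proposition. For $s=N-1$ we have $E_s\lesssim\delta\le\e\le\B^2$, so $E_s'\lesssim\ve^{-1}\delta\B^2$. By Proposition \ref{enprop}, $E_s(t)\le E_s(0)+C\ve^2\delta$. By \eqref{col}, $E_s$ and $\|\omega\|_{H^{N-1}}^2$ are comparable up to $O(\ve^2\delta^2)$, which gives the second claim. \qed

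\section{Dispersive estimates}\label{sec:disp}

Here we prove Proposition \ref{dispprop}. We use only Section \ref{sec:eq}, Lemma \ref{Lp} and Appendix \ref{app:m}.

\subsection{The normal form}
Let $F_2$ be the quadratic Taylor term of $F_u$, as a function of $Y$. We claim that
\begin{equation}\label{Fu}
\|F_u-F_2(Y_L)\|_{H^{50}(\Omega)}\lesssim\e .
\end{equation}
By \eqref{Ybd} and H\"older's inequality, $F_u-F_2(Y_L+Y_w)$ is $O(\sigma_1^3)$ in $H^{50}$. Expand the derivatives of $F_2(Y_L+Y_w)-F_2(Y_L)$ by the Leibniz rule. A product containing an undifferentiated $w$ is $O(\delta)$ in $L^2$, since $\|w\|_{L^\infty}\lesssim\delta$. In the other products we put a derivative of $w$ in $L^2$ and the second factor in $L^\infty$, which gives $O(\delta^{2/3}\sigma_1)$. All these bounds are $O(\e)$.

Thus the right side $\mathcal N$ of \eqref{ueq} equals $Q(u,u)+O_{H^{50}}(\e)$, where $Q(u,u)=i\cL^*F_2(Y_L)$. This is a finite sum of bilinear multipliers acting on $(u_{\pm_1},u_{\pm_2})$, with symbols
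\[
\frac{\ell_1(\xi_1)\ell_2(\xi_2)\ell_3(\xi_3)}{|\xi_1|+|\xi_2|+|\xi_3|},\qquad\xi_3=-\xi_1-\xi_2 .
\]
The $\ell_i$ are homogeneous, each of degree at least $\frac12$, and of total degree $\frac52$. So these symbols have size $\la_{\min}^{1/2}\la_{\max}$. Divide them by $i(|\xi_3|^{1/2}\mp_1|\xi_1|^{1/2}\mp_2|\xi_2|^{1/2})$, and call the resulting operator $\mathcal M$. By Lemma \ref{phase} its symbols have size $\la_{\max}$. Hence, for $s\ge1$ and $\frac1r=\frac1{p_1}+\frac1{p_2}$,
\begin{equation}\label{bil}
\la^{-1/2}\|P_\la Q(f,g)\|_{L^r}+\|P_\la\mathcal M(f,g)\|_{L^r}\lesssim\jb\la^{1-s}\|f\|_{s,p_1}\|g\|_{s,p_2}.
\end{equation}
By \eqref{bil} and Bernstein's inequality, $\|\mathcal N\|_{49,3}\lesssim\sigma^2+\e$ and $\|u\|_{49,3}\lesssim\ve$. The function $f_\la=P_\la u-P_\la\mathcal M(u,u)$ solves
\[
(\pa_t+i\Lambda^{1/2})f_\la=P_\la\big(\mathcal N-Q(u,u)-\mathcal M(\mathcal N,u)-\mathcal M(u,\mathcal N)\big),
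\]
and the right side is $O(\jb\la^{-48}\e)$ in $L^2$. Therefore
\begin{equation}\label{nf}
\begin{aligned}
\|f_\la(0)\|_{L^2}+\|(\pa_t+i\Lambda^{1/2})f_\la\|_{L^1_tL^2_x}&\lesssim\jb\la^{-48}(\ve_0+\ve^2),\\
\|P_\la u-f_\la\|_{L^3_x}&\lesssim\jb\la^{-55}\sigma^2 .
\end{aligned}
\end{equation}
Note also that $\|\sigma^2\|_{L^r(0,T)}\lesssim\ve^2$ for all $r\ge\frac32$.

\subsection{Proof of Proposition \ref{dispprop}}
The Hessian of $|\xi|^{1/2}$ is nondegenerate, so $e^{-it\Lambda^{1/2}}P_1$ maps $L^1$ to $L^\infty$ with norm $O(\jb t^{-1})$. The Strichartz estimates \cite{KT} and scaling give
\[
\|e^{-it\Lambda^{1/2}}P_\la f\|_{L^{9/4}_tL^{18}_x}\lesssim\la^{2/3}\|P_\la f\|_{L^2}.
\]
By \eqref{nf}, Duhamel's formula and Bernstein's inequality,
\[
\|P_\la u\|_{L^{9/4}_tL^{18}_x}\lesssim\la^{1/2}\jb\la^{-47}(\ve_0+\ve^2).
\]
Hence
\[
\|P_\la u\|_{L^3_tL^6_x}\le\|P_\la u\|_{L^{9/4}_tL^{18}_x}^{3/4}\|P_\la u\|_{L^\infty_tL^2_x}^{1/4}\lesssim\la^{3/8}\jb\la^{-60}(\ve_0+\ve^2)^{3/4}\|u\|_{L^\infty_tH^{100}}^{1/4}.
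\]
Multiplying by $\jb\la^{56}$ and summing proves the first claim.

Next let $|\gamma'|\le\frac18\mu^{-1/2}$ and $\la\le\mu$. On the annulus $\la/4\le|\xi|\le4\la$ the group speed is at least $\frac14\la^{-1/2}$. By nonstationary phase, the kernel of $e^{-i(t-s)\Lambda^{1/2}}$, smoothly localized to this annulus and evaluated at $\gamma(t)-\gamma(s)$, is $O(\la^2\jb{\la^{1/2}(t-s)}^{-2})$. The $TT^*$ argument and Schur's test give
\[
\big\|(e^{-it\Lambda^{1/2}}P_\la f)(\gamma(t))\big\|_{L^2_t}\lesssim\la^{3/4}\|P_\la f\|_{L^2}.
\]
By \eqref{nf}, Minkowski's inequality and Bernstein's inequality,
\[
\|P_\la u(t,\gamma(t))\|_{L^2(0,T)}\lesssim\ve\la^{2/3}\jb\la^{-47},\qquad\text{and so}\qquad\|u_\mu(t,\gamma(t))\|_{L^2(0,T)}\lesssim\ve\mu^{-45}.
\]
This holds for every translate of $\gamma$. Since $K\in L^1$, \eqref{curve} follows. \qed

\section{Optimality of the time scale}

\begin{proof}[Proof of Proposition \ref{sharp}]
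The Euler equations are invariant under $\bar v(t)\mapsto c\,\bar v(ct)$, so we may assume that $\|\curl\bar v_0\|_{H^3}=1$ in (E). Let $C_*=T_*+\|\bar v_0\|_{H^{201}}$. For large $n$ take $h_0=0$ and $v_0(x,y)=\ve_1\bar v_0(x,y+n)$.

Suppose that for every such $n$ there is a solution on $[0,C_*/\ve_1]$ with the stated bound. Translate it upwards by $n$, and call the resulting velocity and vorticity $v_n$ and $\omega_n$. They are defined for $y<n-L$. By conservation of energy $v_n$ is bounded in $L^\infty_tL^2$, and by assumption $\omega_n$ is bounded in $L^\infty_tH^3$. Interior elliptic estimates bound $v_n$ in $L^\infty_tH^4_{\rm loc}$, and the vorticity equation then bounds $\pa_t\omega_n$ in $L^\infty_tH^2_{\rm loc}$.

Along a subsequence, $\omega_n$ converges in $C_tL^2_{\rm loc}$ and $v_n$ converges weakly, so we can pass to the limit in the vorticity equation. The limit velocity is divergence-free, lies in $L^\infty_tL^2(\R^3)$, and has its curl in $L^\infty_tH^3(\R^3)$. It is therefore a solution of the Euler equations in $L^\infty([0,C_*/\ve_1];H^4(\R^3))$ with data $\ve_1\bar v_0$. By uniqueness it equals $\ve_1\bar v(\ve_1t)$ for $t<T_*/\ve_1$. This contradicts (E).
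\end{proof}

\appendix

\section{Weighted Sobolev inequalities}\label{app:w}

A \emph{weight} is a function $\rho=K*f$ on $\R^2$ with $0\le f\in L^\infty$. Nonnegative constants are weights, and a weight is either zero or positive everywhere. We have $|\pa^\alpha K|\lesssim K$ and $K*K\approx K$, and $k_\la\lesssim\la^{-1/4}K$ for $\la\le1$. It follows that, uniformly in $\rho$,
\begin{equation}\label{weight}
|\pa^\alpha\rho|\lesssim\rho,\quad\rho(x-x')\lesssim\jb{x'}^{9/4}\rho(x),\quad K*\rho\approx\rho,\quad k_\la*\rho\lesssim(1+\la^{-1/4})\rho .
\end{equation}
For $n\in\mathbb Z^2$, let $\chi_n(x)=\chi_0(x-n)$ be a smooth partition of unity with $\chi_0$ supported in $(-1,1)^2$. Let $Q_n$ be the square $n+(-2,2)^2$ or, for functions on $\Omega$, the column below it. For fixed $r\in\R$, \eqref{weight} and the usual localization property of Sobolev norms give
\begin{equation}\label{loc}
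\|\rho^rf\|_{H^s}^2\approx\sum_n\rho(n)^{2r}\|\chi_nf\|_{H^s}^2\approx\sum_n\rho(n)^{2r}\|f\|_{H^s(Q_n)}^2,\qquad s\ge0.
\end{equation}
On $\R^2$ the first equivalence holds for all real $s$. On $Q_n$ we have the Moser inequalities (see \cite{Taylor})
\begin{equation}\label{moser}
\Big\|\prod f_i\Big\|_{H^s}+\Big\|\prod\pa^{\beta_i}f_i\Big\|_{L^2}\lesssim\sum_i\|f_i\|_{H^s}\prod_{i'\ne i}\|f_{i'}\|_{L^\infty},\qquad\sum|\beta_i|\le s,
\end{equation}
and $\|\F(f)\|_{H^s}\lesssim\|f\|_{H^s}$ if $\F$ is smooth, $\F(0)=0$ and $\|f\|_{L^\infty}$ is small.

Let $S^d$ be the class of smooth symbols with $|\pa^\alpha\ell(\xi)|\lesssim_\alpha\jb\xi^{d-|\alpha|}$.

\begin{lemma}\label{wlem}
The following hold uniformly for positive weights $\rho$ and for $\ell$ in a bounded subset of $S^d$.
\begin{enumerate}
\item[(a)] $\|\rho^r\ell(D)f\|_{H^s}\lesssim\|\rho^rf\|_{H^{s+d}}$, and $\sum_{\la\ge1}\|\rho^rP_\la f\|_{L^2}^2\lesssim\|\rho^rf\|_{L^2}^2$.
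\item[(b)] If $\ell$ vanishes for $|\xi|\le1$ and $s\ge0$, then $\|\rho^r\ell(D)\cH f\|_{H^s(\Omega)}\lesssim\|\rho^rf\|_{H^{s+d-1/2}}$. For $r=\frac12$ this also holds when $\ell$ is instead homogeneous of degree $d\ge1$.
\item[(c)] If $0\le d\le1$ and $|\nabla c|\le\rho^{r'}$, then $\|\rho^r[\ell(D),c]f\|_{L^2}\lesssim\|\rho^{r+r'}f\|_{H^{d-1}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\rho=1$, the first assertions of (a) and (b) follow from Plancherel's theorem, and (c) is the Calder\'on commutator estimate (see \cite{Taylor}). In general, localize the input by $\chi_n$ and the output by $\chi_{n'}$. If $|n-n'|\le10$, use the unweighted estimate; in (c), first replace $c$ by a Lipschitz extension of its restriction to a fixed neighborhood of $n$. If $|n-n'|>10$, use that the kernels of $\ell(D)$ and $\ell(D)\cH$, with all derivatives, decrease rapidly in $|n-n'|$, and exponentially in $z$ in the second case. Then sum, using \eqref{weight} and \eqref{loc}.

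The second assertion of (a) follows by applying the first to $\sum\pm P_\la$ and averaging over the signs. For the second assertion of (b) only the low frequencies remain. For $\la\lesssim1$, \eqref{kernel}, Cauchy--Schwarz and \eqref{weight} give
\[
\|\rho^{1/2}\ell(D)\cH P_\la f\|_{H^s(\Omega)}^2\lesssim\la^{2d-1}\int(k_\la*\rho)|f|^2\lesssim\la^{2d-5/4}\int\rho|f|^2,
\]
and this can be summed.
\end{proof}

\section{Estimates from harmonic analysis}\label{app:m}

A \emph{dyadic block} is a set $\{\xi_1+\xi_2+\xi_3=0,\ \la_i/4\le|\xi_i|\le4\la_i\}$. Its two largest $\la_i$ are comparable. We use as coordinates a frequency $\xi'$ with the smallest $\la_i$ and one of the other two, $\xi''$. A symbol $\Sigma$ has \emph{size} $M$ on the block if
\[
|\pa_{\xi'}^\alpha\pa_{\xi''}^\beta\Sigma|\lesssim_{\alpha,\beta}M\la_{\min}^{-|\alpha|}\la_{\max}^{-|\beta|}.
\]
Sizes multiply. Cut $\Sigma$ off smoothly to the block, and let $\mathcal K(y_1,y_2)$ be its inverse Fourier transform in $(\xi_1,\xi_2)$. On functions $f_i$ in the range of $P_{\la_i}$, the trilinear form with symbol $\Sigma$ is then given by \eqref{block}. When $\la_1\le\la_2$, integration by parts shows that for every $n$
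\begin{equation}\label{kerrep}
\iint|\mathcal K(y_1,y_2)|\jb{\la_{\min}y_1}^n\jb{\la_3y_2}^n\,dy_1dy_2\lesssim_nM .
\end{equation}
In particular the form satisfies H\"older's inequality with constant $O(M)$. The absence of three-wave resonances (see \cite{GMS}) is used in the following form.

\begin{lemma}\label{phase}
For any signs, the reciprocal of $\Phi=\sum_i\pm_i|\xi_i|^{1/2}$ has size $\la_{\min}^{-1/2}$. If $\la_{\min}\ll\la_{\max}$ and the two large frequencies carry the same sign, it has size $\la_{\max}^{-1/2}$.
\end{lemma}

\begin{proof}
Let $r_1\le r_2\le r_3$ be the lengths of the frequencies, so that $r_3\le r_1+r_2$. Then
\[
|\Phi|\ge\sqrt{r_1}+\sqrt{r_2}-\sqrt{r_1+r_2}\ge(2-\sqrt2)\sqrt{r_1}.
\]
In the second case of the lemma, $\Phi$ has size $\la_{\max}^{1/2}$ and $|\Phi|\gtrsim\la_{\max}^{1/2}$. In all other cases $\Phi$ has size $\la_{\min}^{1/2}$, because $|\xi'+\xi''|^{1/2}-|\xi''|^{1/2}$ has size $\la_{\min}\la_{\max}^{-1/2}$. The chain rule completes the proof.
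\end{proof}

\end{document}
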